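\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\good}{\mathrm{good}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\title{Spread 3-uniform hypergraphs have the expected counts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a fixed $3$-uniform hypergraph and let $\epsilon>0$. For each edge $\tau=\{i,j,k\}$ of $H$ let $A_\tau\subseteq X_i\times X_j\times X_k$ have density $\alpha_\tau\ge2^{-d}$. Suppose that no $A_\tau$ has density above $(1+\eta)\alpha_\tau$ on a cylinder intersection of density at least $2^{-Cd^3}$, where $\eta>0$ and $C$ depend only on $H$ and $\epsilon$. We prove that
\[
\P_x\left[x_\tau\in A_\tau\text{ for all }\tau\in H\right]=(1\pm\epsilon)\prod_{\tau\in H}\alpha_\tau .
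\]
This takes the Kelley--Meka method from graphs to $3$-uniform hypergraphs. As an application we obtain quasipolynomial bounds for three-dimensional corners of interleaved products over $SL(2,q)$.
\end{abstract}

\bigskip

\emph{Interleaved products} $x_1y_1x_2y_2\cdots x_ty_t$ mix in every quasirandom group \cite{GV19,DV23}. Over $SL(2,q)$ the product $x_1y_1z_1\cdots x_ty_tz_t$ of three tuples also looks uniform to three parties in the number-on-forehead model, once $t$ is a large enough constant \cite{GV19,DLV24}. Now add a fourth party, with a group element $w$ on her forehead, and ask whether the product equals $w$. Randomized protocols decide this with constant communication. Lower bounds for deterministic protocols amount to a \emph{corners} theorem, and mixing does not directly give one. Derksen, Lee, and Viola \cite{DLV24} propose group products as a source of strong separations of this kind.

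With one party fewer, the passage from mixing to corners is understood. Austin \cite{Aus16} carried it out in quasirandom groups using regularity lemmas. Building on the work of Kelley and Meka \cite{KM23} on three-term progressions, Kelley, Lovett, and Meka \cite{KLM24} replaced regularity with a much weaker condition. A bipartite graph is \emph{spread} if it is not noticeably denser on any large rectangle. Sparse spread graphs have the expected number of triangles \cite{KLM24}, and of every fixed subgraph \cite{FHHK24}. These ideas have led to explicit three-party separations \cite{KLM24,KL25}, to faster combinatorial matrix multiplication \cite{AFKLM24}, and to quasipolynomial bounds for two-dimensional corners \cite{JLO24,JLLOS25}.

These arguments rest on the positivity of Gram matrices, which has no evident analogue for functions of three variables. Kelley and Lyu \cite{KL25} ask whether the method extends to hypergraphs, and to four or more parties. We show that it extends to all $3$-uniform hypergraphs, and to four parties.

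All sets below are finite. A \emph{cylinder intersection} in $X_1\times X_2\times X_3$ is a set of the form $\{x:(x_i,x_j)\in T_{ij}\text{ for all }i<j\}$. A set $A\subseteq X_1\times X_2\times X_3$ of density $\alpha$ is \emph{$(P,\eta)$-spread} if $|A\cap T|\le(1+\eta)\alpha|T|$ for every cylinder intersection $T$ of density at least $2^{-P}$. For a set $e$ of indices we write $X_e=\prod_{i\in e}X_i$.

\begin{theorem}\label{thm:count}
For every $3$-uniform hypergraph $H$ on $\{1,\ldots,v\}$ and every $\epsilon>0$ there are $\eta>0$ and $C$ such that the following holds for all $d\ge1$. If for each $\tau\in H$ the set $A_\tau\subseteq X_\tau$ has density $\alpha_\tau\ge2^{-d}$ and is $(Cd^3,\eta)$-spread, then a uniform $x\in X_1\times\cdots\times X_v$ satisfies
\[
\P\left[x_\tau\in A_\tau\text{ for all }\tau\in H\right]=(1\pm\epsilon)\prod_{\tau\in H}\alpha_\tau .
\]
\end{theorem}

For comparison, let $H$ be the tetrahedron and let all four densities be $\alpha$. The classical counting lemma (see \cite{Gow06}) needs two-sided discrepancy $\alpha^{O(1)}$ on cylinder intersections, and arranging this costs a factor exponential in $1/\alpha$. Theorem \ref{thm:count} needs only a one-sided bound, whose precision $\eta$ does not depend on $\alpha$. Such a bound is reached after $O(\log1/\alpha)$ density increments.

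Each increment restricts the pairs of coordinates to sparse graphs. So we prove our main inequality relative to such graphs, and this yields the next result. Call $E\subseteq X_1\times X_2\times X_3\times W$ a \emph{test} if every section $E_w=\{x:(x,w)\in E\}$ is a cylinder intersection.

\begin{theorem}\label{thm:transfer}
There is an absolute constant $C$ such that the following holds for all integers $d\ge2$. Let $S$ be a distribution on $X_1\times X_2\times X_3\times W$ and let $\nu$ be the uniform distribution. Suppose that $|S(E)-\nu(E)|\le2^{-d^C}$ for every test $E$. Then every test $E$ satisfies
\[
\P_{(x,w)\sim S}\left[x\in E_w\ \text{ and }\ \P_{w'\in W}[x\in E_{w'}]\le2^{-d^C}\right]<2^{-d}.
\]
\end{theorem}

For $x,y,z\in G^t$ write $\pi(x,y,z)=x_1y_1z_1\cdots x_ty_tz_t$. A \emph{corner} consists of four points $(x,y,z)$, $(x',y,z)$, $(x,y',z)$, $(x,y,z')$ with
\[
\pi(x',y,z)=\pi(x,y',z)=\pi(x,y,z')\ne\pi(x,y,z).
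\]
For $t=1$ and abelian $G$ this is the usual three-dimensional corner.

\begin{corollary}\label{cor:group}
There are absolute constants $t$ and $c>0$ such that the following holds for $G=SL(2,q)$ with $q$ large. Every subset of $(G^t)^3$ of density at least $2^{-(\log|G|)^c}$ contains a corner. Consequently, four parties with $x,y,z,w$ on their foreheads need at least $(\log|G|)^c$ bits to verify that $\pi(x,y,z)=w$, even nondeterministically.
\end{corollary}

The input length here is $O(\log|G|)$. With public coins $O(1)$ bits suffice, because one party knows $\pi(x,y,z)$ and another knows $w$. The explicit four-party lower bounds of \cite{BDPW10} for problems of this form are logarithmic in the input length.

The new idea is to work with the Schatten $3$-norm. This norm controls triangle counts, it stays small on spread graphs however sparse they are, and it satisfies a Bessel-type inequality. We apply that inequality to the intersection of many random links of a spread hypergraph. This turns an upper bound of constant precision into exponentially strong cancellation. Inequality \eqref{eq:gram} and Claim \ref{claim:star} below are variants of arguments in \cite{KM23,KLM24}, and Claim \ref{claim:partition} is in the spirit of the decompositions in \cite{AFKLM24,JLLOS25}. We include their proofs. Our argument does not handle $4$-uniform hypergraphs, nor the case $t=1$ of Corollary \ref{cor:group}.

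\paragraph{Notation and the main claim.}

Logarithms are in base $2$, and expectations are uniform unless a distribution is named. A \emph{box} is a product set. Fix $H$, sets $X_1,\ldots,X_v$, and $0<\eta\le1/4$. A \emph{system} consists of a function $\gamma_e:X_e\to[0,2^D]$ for every pair $e$ of indices, and a function $f_\tau:X_\tau\to[0,2^\ell]$ for every $\tau\in H$. Here $D,\ell\ge0$. We write $\gamma_\tau$ for the product of the three $\gamma_e$ with $e\subset\tau$, and $\kappa$ for the product of all the $\gamma_e$. The system is \emph{$(p,P,\eta)$-spread} if
\begin{align}
\E[\gamma_e1_R]&\le(1+\eta)\E[1_R]+2^{-P},\label{eq:s2}\\
\E[\gamma_\tau f_\tau1_T]&\le(1+\eta)\E[\gamma_\tau1_T]+2^{-p}\E[1_R]+2^{-P}.\label{eq:s3}
\end{align}
In \eqref{eq:s2}, $R$ is any box in $X_e$. In \eqref{eq:s3}, $R$ is any box in $X_\tau$ and $T\subseteq R$ is any cylinder intersection.

A function with values in $[0,1]$ is an average of indicators. So both inequalities remain true when the factors defining $R$ and $T$ take values in $[0,1]$. In particular, suppose that $0\le\Phi\le B$, and that for each fixing of the other variables $\Phi$ is a function of $x_i$ times a function of $x_j$. Then
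\begin{equation}
\E[\gamma_{ij}\Phi]\le(1+\eta)\E[\Phi]+2^{-P}B.\label{eq:remove}
\end{equation}

Upper bounds on counts are easy. A \emph{complex} $L$ consists of vertices, each with a type in $\{1,\ldots,v\}$, together with some edges and some triples. An edge joins two vertices of different types. The types of a triple form a member of $H$, and its three pairs must be edges. The \emph{size} of $L$ is its number of edges and triples. Give each vertex of type $i$ an independent uniform value in $X_i$. Let $\Lambda(L)$ be the expectation of the product of the corresponding $\gamma_e$ over the edges and $f_\tau$ over the triples.

\begin{claim}\label{claim:upper}
Let the system be $(p,P,\eta)$-spread, and let $L$ have at most $M$ vertices and size $s$. If $p\ge3M\ell+\log(2/\eta)$ and $P\ge s(D+\ell)+\log(2/\eta)$ then $\Lambda(L)\le(1+2\eta)^s$. If $L$ has no triples, only \eqref{eq:s2} and the bound on $P$ are needed.
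\end{claim}

\begin{proof}
Induct on $s$. If there are no triples, remove an edge using \eqref{eq:remove}. Otherwise pick a triple $\tau$ and fix the variables outside it. At most $3M$ other triples share an edge with $\tau$, and after scaling they play the role of $T$ in \eqref{eq:s3}. The factors that involve at most one vertex of $\tau$ play the role of $R$. Hence
\[
\Lambda(L)\le(1+\eta)\Lambda(L-\tau)+2^{3M\ell-p}\Lambda(L')+2^{s(D+\ell)-P},
\]
where $L'$ is obtained by deleting the three edges of $\tau$ and every triple containing one of them. By induction this is at most $(1+2\eta)^{s-1}(1+\eta+\eta/2+\eta/2)$.
\end{proof}

Lower bounds come from the next claim. Pick $\tau\in H$, relabel so that $\tau=\{1,2,v\}$, and put $f=f_\tau$. Write $x=(x_1,\ldots,x_{v-1})$ and $w=x_v$. Let $a=\gamma_{1v}\gamma_{2v}$. Let $b$ be the product of all functions of the system that involve $w$, other than $\gamma_{1v}$, $\gamma_{2v}$, and $f$. Define the following functions of $x$:
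\[
n=\E_w[a],\quad n'=\E_w[af],\quad N=\E_w[ab],\quad N'=\E_w[abf],\quad\Delta=\frac{N'n-Nn'}{2}.
\]
Thus $\Delta$ measures the correlation of $f$ and $b$ as $w$ varies. Note that $n$ and $n'$ depend only on $(x_1,x_2)$.

\begin{claim}[Main claim]\label{claim:main}
There is $c_v$, depending only on $v$, such that the following holds. Let $k\le m$ be positive even integers with $D+\ell m\le\eta m^2$. Let the system be $(p,P,\eta)$-spread, where $p\ge c_vm\ell+\log(2/\eta)$ and $P\ge c_vm^2(D+\ell)+\log(2/\eta)$. Then
\begin{equation}
\E\left[\kappa\,\Delta^k(nn')^{m-k}\right]\le(k/m)^{k/3}e^{c_v\eta m}.\label{eq:main}
\end{equation}
\end{claim}

\paragraph{Proof of Theorem \ref{thm:count} from the main claim.}

Implied constants here depend only on $H$, which we take to be non-empty. Let $\beta$ be the reciprocal of a large integer, and set
\[
\eta=\beta^2,\qquad k=2\lceil|H|d/\beta\rceil,\qquad m=k/\beta.
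\]
Take $\gamma_e=1$ and $f_\tau=1_{A_\tau}/\alpha_\tau$, so that $D=0$ and $\ell=d$. This system is $(p,Cd^3-d,\eta)$-spread for every $p$. So the main claim applies, to $H$ and to all its subhypergraphs, if $C$ is large in terms of $H$ and $\beta$.

Write $\Lambda(H)=\E\prod_{\tau\in H}f_\tau$. Claim \ref{claim:upper} gives $\Lambda(H)\le1+O(\eta)$. For the lower bound it is enough to show that $\Lambda(H)\ge\Lambda(H-\tau)-O(\beta^{1/3})$, since we can then delete the triples one by one.

Let $u(x)$ be the product of those functions of the system that do not involve $w$. Then $\Lambda(H)=\E[uN']$ and $\Lambda(H-\tau)=\E[uN]$. Also $n=1$, so $N'=Nn'+2\Delta$. Call $(x_1,x_2)$ good if $n'\ge1-\beta$. Since $\E[n']=1$, applying \eqref{eq:s3} to the set of good pairs shows that the other pairs have density at most $2\beta$. Removing the triples of $H-\tau$ one at a time with \eqref{eq:s3}, we see that these other pairs contribute $O(\beta)$ to $\E[uN]$. Therefore
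\[
\Lambda(H)\ge\E[u1_\good N']\ge\Lambda(H-\tau)-O(\beta)-2\E[u1_\good|\Delta|].
\]
On good pairs $(n')^{m-k}\ge e^{-2\beta m}=e^{-2k}$. By H\"older's inequality, the bound $u\le2^{|H|d}\le2^k$, and \eqref{eq:main},
\[
\E[u1_\good|\Delta|]\le(\E u)^{1-1/k}\left(2^k\,\E[1_\good\Delta^k]\right)^{1/k}=O(\beta^{1/3}).
\]
This proves the theorem.

\paragraph{Proof of the main claim.}

We start with three facts about matrices. Give finite sets arbitrary non-negative measures, not necessarily of mass one, and regard a real function $F(x,y)$ as an integral operator. We write $\|F\|_r$ for the $L_r$ norm of the function, and $\|F\|_{S_3}$ for the $\ell_3$ norm of the singular values of the operator.

First, for even $r$ and functions $F(x,y)$ and $G(z,y)$,
\begin{equation}
\|FG^*\|_r^2\le\|FF^*\|_r\|GG^*\|_r.\label{eq:gram}
\end{equation}
Indeed, $\|FG^*\|_r^r$ is the inner product of $\int_x\prod_jF(x,y_j)$ and $\int_z\prod_jG(z,y_j)$ as functions of $(y_1,\ldots,y_r)$. Their squared norms are $\|FF^*\|_r^r$ and $\|GG^*\|_r^r$.

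Second, for even $m$,
\begin{equation}
\|F\|_{S_3}^3\le\|F\|_\infty^{1/m}\,\|F\|_1^{1-1/m}\,\|FF^*\|_m^{1/2}\,\|F^*F\|_m^{1/2}.\label{eq:schatten}
\end{equation}
To see this let $G=(F^*F)^{1/2}$. Then
\[
\|F\|_{S_3}^3=\tr(F^*FG)=\langle F,FG^*\rangle\le\|F\|_{m/(m-1)}\|FG^*\|_m.
\]
The first factor is at most $\|F\|_\infty^{1/m}\|F\|_1^{1-1/m}$. For the second use \eqref{eq:gram} and $GG^*=F^*F$.

Third, given operators $F_\sigma$ for $\sigma\in\{-1,1\}^m$, put $\widehat F_I=\E_\sigma[F_\sigma\prod_{l\in I}\sigma_l]$ for $I\subseteq[m]$. Then
\begin{equation}
\sum_I\|\widehat F_I\|_{S_3}^3\le\E_\sigma\|F_\sigma\|_{S_3}^3.\label{eq:bessel}
\end{equation}
With exponent $2$ in place of $3$ this is Parseval's identity, and with exponent $\infty$ it is the triangle inequality. So \eqref{eq:bessel} follows from the Riesz--Thorin theorem for Schatten classes, applied to block-diagonal operators. For this theorem, and for H\"older's inequality $|\tr(FGG')|\le\|F\|_{S_3}\|G\|_{S_3}\|G'\|_{S_3}$, see \cite[Chapter 2]{Sim05}.

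We now write the left-hand side of \eqref{eq:main} as a trace. Let $w_0$ be the last variable of $\kappa$. Pick independent uniform $w_l^+,w_l^-\in X_v$ for $l\le m$, and put $f_l^\pm=f(x_1,x_2,w_l^\pm)$. Define functions of $(x_1,x_2)$ by
\[
F_\sigma=\gamma_{12}\prod_{l\le m}f_l^{\sigma_l},\qquad\text{so that}\qquad
\widehat F_I=\gamma_{12}\prod_{l\in I}\frac{f_l^+-f_l^-}{2}\prod_{l\notin I}\frac{f_l^++f_l^-}{2}.
\]
For fixed $x$ we have
\[
\Delta=\E\left[a(w_l^+)a(w_l^-)b(w_l^+)\frac{f_l^+-f_l^-}{2}\right],\qquad
nn'=\E\left[a(w_l^+)a(w_l^-)\frac{f_l^++f_l^-}{2}\right].
\]
Hence the left-hand side of \eqref{eq:main} equals $\E[\widehat F_{[k]}\Theta]$, where
\[
\Theta=\prod_{e\ne\{1,2\}}\gamma_e(x,w_0)\prod_{l\le m}a(x,w_l^+)a(x,w_l^-)\prod_{l\le k}b(x,w_l^+).
\]

The only triple containing $1$, $2$, and $v$ is $\tau$. So no function of the system occurring in $\Theta$ involves both $x_1$ and $x_2$. Fix all the $w$'s and let $y=(x_3,\ldots,x_{v-1})$, which ranges over a single point if $v=3$. Then
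\[
\Theta=\omega_1(x_1)\,\omega_2(x_2)\,\omega_3(y)\,G(x_2,y)\,G'(y,x_1).
\]
Here $G$ collects the factors that involve both $x_2$ and a coordinate of $y$, $G'$ does the same for $x_1$, and the $\omega_i$ collect the rest. Use $\omega_1,\omega_2,\omega_3$ as the densities of the measures on the three spaces. The average over $x$ becomes a trace, and we get
\begin{equation}
\E[\widehat F_{[k]}\Theta]=\E\,\tr(\widehat F_{[k]}GG')\le
\left(\E\|\widehat F_{[k]}\|_{S_3}^3\cdot\E\|G\|_{S_3}^3\cdot\E\|G'\|_{S_3}^3\right)^{1/3},\label{eq:trace}
\end{equation}
where the expectations after the first one are over the $w$'s.

Let $F$ be any of $F_\sigma$, $G$, $G'$. We show that
\begin{equation}
\E\|F\|_{S_3}^3\le e^{O(\eta m)},\label{eq:bounded}
\end{equation}
with implied constants depending only on $v$. We have $\|F\|_\infty\le2^{v(D+\ell m)}\le2^{v\eta m^2}$. So \eqref{eq:schatten} and H\"older's inequality give
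\[
\E\|F\|_{S_3}^3\le2^{v\eta m}\left(\E\|F\|_1\right)^{1-1/m}\left(\E\|FF^*\|_m^m\right)^{1/(2m)}\left(\E\|F^*F\|_m^m\right)^{1/(2m)}.
\]
Since $F\ge0$, each of the three expectations is $\Lambda(L)$ for some complex $L$. Its vertices are the $2m+1$ variables $w$, together with $1$ and $1$, or $2$ and $m$, or $m$ and $2$ copies of the two arguments of $F$. Every triple does come with its three edges: the edge that avoids the $w$'s is supplied by $\kappa$, and the other two by $a$ and $b$. All three complexes have $O(m)$ vertices. The first has size $O(m)$ and the other two have size $O(m^2)$. Claim \ref{claim:upper} now gives \eqref{eq:bounded}.

Finally, the measures $\omega_1$ and $\omega_2$ are unchanged when the indices $l\le m$ are permuted. So $\E\|\widehat F_I\|_{S_3}^3$ is the same for all $I$ of size $k$. By \eqref{eq:bessel} and \eqref{eq:bounded},
\[
\E\|\widehat F_{[k]}\|_{S_3}^3\le\binom mk^{-1}e^{O(\eta m)}\le(k/m)^ke^{O(\eta m)}.
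\]
Substituting this and \eqref{eq:bounded} into \eqref{eq:trace} yields \eqref{eq:main}.

\paragraph{Proof of Theorem \ref{thm:transfer}.}

We use two claims about graphs, which are verified afterwards. From now on implied constants are absolute.

\begin{claim}\label{claim:star}
Let $j\le3$. For $i\le j$ let $\gamma_i:X_i\times Y\to[0,2^D]$ have mean $1$ and satisfy \eqref{eq:s2}. Let $r$ be even, let $1/\sqrt\eta$ be an integer, and let $P\ge4rD/\sqrt\eta+\log(2/\eta)$. Call $x_i$ good if $|\E_y\gamma_i(x_i,y)-1|\le\sqrt\eta$, and call $(x_1,\ldots,x_j)$ good if all its coordinates are. Then all but a $3\sqrt\eta$ fraction of each $X_i$ is good, and
\[
\Big\|1_\good\cdot\Big(\E_y\prod_{i\le j}\gamma_i(x_i,y)-1\Big)\Big\|_r=O(\eta^{1/4}).
\]
\end{claim}

Put $X_4=W$. A \emph{cell} consists of a box $B=B_1\times\cdots\times B_4$ and six graphs $\Gamma_e\subseteq B_e$. We identify it with the set $K$ of points of $B$ whose six pairs are all edges. Its \emph{density} is $|K|/|B|$. It is \emph{$(P,\eta)$-regular} if each $\Gamma_e$ is non-empty and $\gamma_e=1_{\Gamma_e}|B_e|/|\Gamma_e|$ satisfies \eqref{eq:s2} on $B_e$. Every cell is a test.

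\begin{claim}\label{claim:partition}
Let $D,P\ge2$ be integers. A cell with box $B$ can be partitioned into at most $2^{(DP/\eta)^{O(1)}}$ cells so that the following holds for every $z\ge2^{-D}$. The parts that are not $(P,\eta)$-regular, or have density at most $z$, contain at most $D^{O(1)}z|B|$ points in total.
\end{claim}

\emph{Parameters.} Fix a small absolute constant $\beta\le1/100$, and then a much smaller one $\eta$, with $1/\beta$ and $1/\sqrt\eta$ integers. By increasing $C$ we may assume that $d$ is large. We write $o(1)$ for a quantity that can be made as small as we like by taking $\eta$ small and then $d$ large. Set
\[
k=2d^3,\quad m=k/\beta,\quad\ell=2d,\quad p=\lceil2c_4m\ell\rceil,\quad D=30pd/\eta,\quad P=d^{12}.
\]
Thus $m$, $p$, and $D$ have order $d^3$, $d^4$, and $d^5$. The exponents in the expressions $d^{O(1)}$ below do not depend on $C$. So for large $C$ the error $\xi=2^{-d^C}$ is negligible, even after multiplication by $2^{d^{O(1)}}$.

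Let $A\subseteq E$ be the event in the theorem, and suppose that $S(A)\ge2^{-d}$.

\emph{Density increment.} For a cell $K$ put $\alpha(K)=S(A\cap K)/\nu(K)$. We maintain a $(2P,\eta)$-regular cell $K$ with box $B$ and $\alpha(K)\ge2^{-d}$, starting with the whole space. Suppose that some cell $K'\subseteq K$ with box $B'\subseteq B$ satisfies
\begin{equation}
\frac{S(A\cap K')}{S(A\cap K)}>(1+\eta)\frac{|K'|}{|K|}+2^{-p}\frac{|B'|}{|B|}+2^{-P}.\label{eq:increment}
\end{equation}
Since $S(K')\le\nu(K')+\xi$, this forces
\[
|K'|/|K|\ge2^{-d-1}\left(2^{-p}|B'|/|B|+2^{-P}\right).
\]
Partition $K'$ by Claim \ref{claim:partition}, with $2P$ in place of $P$, and let $z=2^{-3p}|K|/|B|$. Discard the parts that are irregular or have density at most $z$. They contain at most $D^{O(1)}z|B'|\le2^{-p}|K'|$ points. Also discard the parts whose size is less than $2^{-p}|K'|$ divided by the number of parts. Each part is a test, so the discarded parts have total $S$-measure at most $2^{2-p}\nu(K')$. As $\alpha(K')\ge(1+\eta)\alpha(K)$, some remaining part $K''$ has $\alpha(K'')\ge(1+\eta/2)\alpha(K)$. Replace $K$ with $K''$.

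A step divides the density of the cell by at most $2^{3p}$, and divides $\nu(K)$ by at most $2^{d^{O(1)}}$. So during the first $9d/\eta$ steps we have $z\ge2^{-D}$ and $\nu(K)\ge2^{-d^{O(1)}}$. This justifies the use of Claim \ref{claim:partition} and the neglect of $\xi$. It also gives $\alpha(K)\le2$, so the process stops within that many steps. We end with a regular cell $K$ of density at least $2^{-D}$, with $\nu(K)\ge2^{-d^{O(1)}}$, for which \eqref{eq:increment} never holds.

\emph{A spread system.} From now on expectations are over the box $B$ of $K$. We have $\gamma_e\le2^D$ for all $e$. The uniform distribution on $K$ has density function $\kappa/\E[\kappa]$. Apply Claim \ref{claim:star} with $r=D$ to $\gamma_{14},\gamma_{24},\gamma_{34}$. Using H\"older's inequality on the good $x$, and \eqref{eq:remove} on the others, we obtain
\[
\E[\kappa]\ge\E[\gamma_{12}\gamma_{13}\gamma_{23}]-o(1).
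\]
In the same way $\E[\gamma_{12}\gamma_{13}\gamma_{23}]\ge\E[\gamma_{12}]-o(1)$. So $\E[\kappa]\ge1-o(1)$.

Let $\tau=\{i,j,4\}$ and let $T\subseteq B_\tau$ be any set. Use \eqref{eq:remove} to remove the three $\gamma_e$ with $e\not\subset\tau$. This shows that the fraction of $K$ lying over $T$ is at most
\begin{equation}
(1+o(1))\E[\gamma_\tau1_T]+2^{-P-1}.\label{eq:fibre}
\end{equation}
Let $\mu$ be $S$ conditioned on $A\cap K$, and let $\mu_\tau$ be its marginal on $B_\tau$. If $T$ is a cylinder intersection inside a box $R\subseteq B_\tau$, then the points of $K$ over $T$ form a cell whose box is the part of $B$ over $R$. So the failure of \eqref{eq:increment} gives, for some $\eta'=o(1)$ with $\eta'\ge\eta$,
\begin{equation}
\mu_\tau(T)\le(1+\eta')\E[\gamma_\tau1_T]+2^{-p}\E[1_R]+2^{1-P}.\label{eq:marginal}
\end{equation}

Write the density function of $\mu_\tau$ as $\gamma_\tau g_\tau$, with $g_\tau=0$ outside the support of $\mu_\tau$. Let $J_\tau=\{g_\tau>2^\ell\}$. Let $f_\tau$ equal $g_\tau$ outside $J_\tau$, and $0$ on $J_\tau$. By \eqref{eq:marginal}, the six $\gamma_e$ and the three $f_\tau$ form a $(p,P-1,\eta')$-spread system. The truncation loses little. Indeed $\E[\gamma_\tau1_{J_\tau}]\le2^{-2d}$, and the points of $K$ over $J_\tau$ form a test. So \eqref{eq:fibre} and $\alpha(K)\ge2^{-d}$ give $\mu_\tau(J_\tau)=O(2^{-d})$.

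\emph{Typical points of $\mu$.} List the three triples as $\tau_1,\tau_2,\tau_3$. For $0\le h\le3$ put
\[
N_h(x)=\E_w\left[\gamma_{14}\gamma_{24}\gamma_{34}f_{\tau_1}\cdots f_{\tau_h}\right].
\]
For $\tau_h=\{i,j,4\}$ put
\[
n_h=\E_w[\gamma_{i4}\gamma_{j4}],\qquad n_h'=\E_w[\gamma_{i4}\gamma_{j4}f_{\tau_h}],\qquad\Delta_h=\frac{N_hn_h-N_{h-1}n_h'}{2}.
\]
We show that with $\mu$-probability $1-o(1)$ we have, for $h=1,2,3$,
\begin{equation}
|N_0-1|\le\beta,\qquad|n_h-1|\le\beta,\qquad n_h'\ge1-\beta,\qquad|\Delta_h|\le1/100.\label{eq:typical}
\end{equation}

Define good points as in Claim \ref{claim:star} for $\gamma_{14},\gamma_{24},\gamma_{34}$. By \eqref{eq:marginal} and \eqref{eq:remove}, $x$ is good with $\mu$-probability $1-o(1)$. Let $\Phi(x)$ be one of the non-negative functions
\[
1_\good(N_0-1)^D,\qquad1_\good(n_h-1)^D,\qquad\Delta_h^k(n_hn_h')^{m-k}.
\]
Expand the powers using independent copies of $w$. This writes $\Phi$ as a signed combination of products of bounded non-negative functions, each of at most two coordinates of $x$. Passing to level sets, $1_K\Phi$ is a linear combination of indicators of tests, and the absolute values of the coefficients sum to at most $2^{d^{O(1)}}$. The hypothesis on $S$ therefore gives
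\[
\E_\mu[\Phi]\le\frac{\E_S[1_K\Phi]}{2^{-d}\nu(K)}\le2^{d+1}\E[\kappa\Phi]+2^{d^{O(1)}}\xi.
\]
For the first two choices of $\Phi$, Claim \ref{claim:star} and $\kappa\le2^{6D}$ bound this by $O(\eta^{1/4})^D$. Markov's inequality then gives the first two parts of \eqref{eq:typical}.

For the third part let $\tau_h=\{i,j,4\}$, and let $T$ be the event $n_h'<1-\beta$, which depends only on $(x_i,x_j)$. Put $\rho=\E[\gamma_{ij}1_T]$. The definition of $f_{\tau_h}$ gives
\[
\mu(T)\le\E[\gamma_{ij}n_h'1_T]+o(1)\le(1-\beta)\rho+o(1).
\]
Applying \eqref{eq:marginal} and \eqref{eq:remove} to the complement of $T$ gives $1-\mu(T)\le1-\rho+o(1)$. Adding the two bounds, $\beta\rho=o(1)$. Hence $\mu(T)=o(1)$.

For the last part apply the main claim to the hypergraph $\{\tau_1,\ldots,\tau_h\}$ and the triple $\tau_h$. Its hypotheses hold for large $d$, because $D+\ell m$ has order $d^5$, $m^2$ has order $d^6$, and $m^2(D+\ell)$ has order $d^{11}$. For the third choice of $\Phi$ we get $\E_\mu[\Phi]\le2^{d+2}\beta^{k/3}e^{c_4\eta'm}$. Where $n_h,n_h'\ge1-\beta$ we have $(n_hn_h')^{m-k}\ge e^{-4k}$. So the $\mu$-probability that this holds and $|\Delta_h|>1/100$ is at most
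\[
2^{d+2}\left(100\,\beta^{1/3}e^{4+c_4\eta'/\beta}\right)^k,
\]
which is $o(1)$ if $\beta$ was chosen small enough. This proves \eqref{eq:typical}.

\emph{Conclusion.} Take $(x,w)\in A$ satisfying \eqref{eq:typical}. Then $N_0\ge0.99$ and $N_h\ge(0.99N_{h-1}-0.02)/1.01$, so $N_3(x)\ge1/2$. The function of $w'$ averaged in $N_3(x)$ is at most $2^{3D+3\ell}$. If it is non-zero at $w'$, then each pair of coordinates of $x$ extends to a point of $E_{w'}$. Since $E_{w'}$ is a cylinder intersection, this means that $x\in E_{w'}$. Hence
\[
\P_{w'\in W}[x\in E_{w'}]\ge2^{-3D-3\ell-1}\frac{|B_4|}{|W|}\ge2^{-3D-3\ell-1}\nu(K)>2^{-d^C}.
\]
This contradicts the definition of $A$, and proves the theorem.

\paragraph{Proof of Claim \ref{claim:star}.}

Apply \eqref{eq:s2} to the rows of $\gamma_i$ with mean at least $1-\sqrt\eta$. Since $\E[\gamma_i]=1$, the other rows form at most a $2\sqrt\eta$ fraction. Applying \eqref{eq:s2} to the rows with mean above $1+\sqrt\eta$ shows that these form at most a $\sqrt\eta$ fraction.

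Let $\tilde\gamma_i$ be $\gamma_i$ divided by its row mean on good rows, and $1$ on the other rows. All its rows have mean $1$, so
\[
\Psi:=(\tilde\gamma_i-1)(\tilde\gamma_i-1)^*=\tilde\gamma_i\tilde\gamma_i^*-1.
\]
Every moment of $\Psi$ is non-negative, because $\E[\Psi^s]=\E_{y_1,\ldots,y_s}\big(\E_x\prod_l(\tilde\gamma_i(x,y_l)-1)\big)^2$. Also $0\le1+\Psi\le\max\{1,(1-\sqrt\eta)^{-2}\gamma_i\gamma_i^*\}$. With $s=r/\sqrt\eta$, Claim \ref{claim:upper} gives
\[
\eta^{-r/2}\,\E[\Psi^r]\le\binom sr\E[\Psi^r]\le\E[(1+\Psi)^s]\le1+\left(\frac{1+2\eta}{1-\sqrt\eta}\right)^{2s}=e^{O(r)}.
\]
So $\|\Psi\|_r=O(\sqrt\eta)$. Next, on good points,
\[
\E_y\prod_{i\le j}\tilde\gamma_i-1=\sum_{i\le j}(\tilde\gamma_i-1)F_i^*,\qquad\text{where}\quad F_i=\prod_{l<i}1_\good(x_l)\,\tilde\gamma_l(x_l,y).
\]
We have $F_i\le4\prod_{l<i}\gamma_l$, so $\|F_iF_i^*\|_r=O(1)$ by Claim \ref{claim:upper}. By \eqref{eq:gram} each summand has $L_r$ norm $O(\eta^{1/4})$. Finally, on good points $\E_y\prod_i\gamma_i$ and $\E_y\prod_i\tilde\gamma_i$ differ by a factor $1+O(\sqrt\eta)$.

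\paragraph{Proof of Claim \ref{claim:partition}.}

Put $\theta=1/(144(D+2)^6)$, and $\epsilon_j=\theta^{6-j}\eta/4$ for $0\le j\le6$. Let $P_6=P+\log(1/\epsilon_0)$, and for $j=5,\ldots,0$ let
\[
Q_j=4P_{j+1}/\epsilon_0,\qquad P_j=P_{j+1}+DQ_j+1.
\]
The numbers $P_j$ and $Q_j$ are at most $(DP/\eta)^{O(1)}$.

In one \emph{round} we process the six graphs in turn. After $j$ steps each active cell has the following property, with expectations taken over its own box. For each processed graph $\Gamma_e$ there is $\delta_e>0$ such that
\begin{equation}
\E[1_{\Gamma_e}]\ge(1-\epsilon_j)\delta_e,\qquad
\E[1_{\Gamma_e}1_R]\le\delta_e\left((1+\epsilon_0)\E[1_R]+2^{-P_j}\right)\text{ for all boxes }R.\label{eq:invariant}
\end{equation}
Suppose that the next graph is $\Gamma_{12}$.

First delete from the first two sides of the box every vertex whose normalized degree in some processed graph $\Gamma_e$ is below $(1-\epsilon_{j+1})\delta_e$. Apply \eqref{eq:invariant} to the vertices whose degree in $\Gamma_e$ is not this low. It shows that $\Gamma_e$ causes the deletion of at most a $(\epsilon_j+2\epsilon_0)/\epsilon_{j+1}\le3\theta$ fraction of a side. At most four processed graphs are involved. The deleted points form two cells, whose boxes make up at most a $12\theta$ fraction of the current box. We set these two cells aside.

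Now split $\Gamma_{12}$ greedily on the vertices that remain. As long as it has density at least $2^{-D}$, choose a box $R$ that maximizes the density of $\Gamma_{12}$ in $R$ times $\E[1_R]^{1/Q_j}$. Remove the edges in $R$, and let them define a new active cell whose first two sides are those of $R$. The edges left at the end define a cell of density below $2^{-D}$, which we call sparse.

Each chosen $R$ has $\E[1_R]\ge2^{-DQ_j}$ and is at least as dense as the current graph. So its removal multiplies the density of the graph by at most $1-\E[1_R]$. Hence the new boxes, including that of the sparse cell, have total size at most $D+2$ times the old box. There are at most $(D+2)2^{DQ_j}$ of them.

We check \eqref{eq:invariant} with $j+1$ in place of $j$ in a new active cell. An earlier graph has had at most one of its sides restricted, and all vertices left on that side have normalized degree at least $(1-\epsilon_{j+1})\delta_e$. This gives its lower bound. Its upper bound holds because the box shrank by a factor of at most $2^{DQ_j+1}$. For the new graph let $\delta_{12}$ be its density. By maximality,
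\[
\E[1_{\Gamma_{12}}1_R]\le\delta_{12}\E[1_R]^{1-1/Q_j}
\]
for every box $R$ within the new cell. This gives the upper bound, on considering separately whether or not $\E[1_R]\ge2^{-2P_{j+1}}$.

After six steps \eqref{eq:invariant} implies that all active cells are $(P,\eta)$-regular. The boxes of the regular and sparse cells have total size $D^{O(1)}|B|$. Those of the cells set aside have total size at most $72\theta(D+2)^6|B|=|B|/2$. Run another round on each cell set aside, and continue for $D$ rounds in all. The cells still set aside contain at most $2^{-D}|B|$ points. All other cells are regular or sparse, and their boxes have total size $D^{O(1)}|B|$. The number of cells is at most $2^{(DP/\eta)^{O(1)}}$. The claim follows.

\paragraph{Proof of Corollary \ref{cor:group}.}

We use the following case of \cite[Theorem 1]{DLV24}, applied to three parties who send one bit each; see also \cite{GV19}. There is an absolute constant $t$ such that for $G=SL(2,q)$, every cylinder intersection $T\subseteq(G^t)^3$, and all $g,h\in G$, a uniform $u\in(G^t)^3$ satisfies
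\[
\big|\P[u\in T\mid\pi(u)=g]-\P[u\in T\mid\pi(u)=h]\big|\le1/|G|.
\]
Let $S$ be the distribution of $(u,\pi(u))$. Since $\pi(u)$ is uniform, $|S(E)-\nu(E)|\le1/|G|$ for every test $E$. So Theorem \ref{thm:transfer} applies with $W=G$ and $d=\lfloor(\log|G|)^{1/C}\rfloor$.

Let $A\subseteq(G^t)^3$ have density at least $2^{-d}$. Let $E_w$ consist of the points each of whose three pairs of coordinates extends to a point of $A$ with product $w$. This defines a test, and every $u\in A$ lies in $E_{\pi(u)}$. By the theorem, some $u\in A$ lies in $E_w$ for more than $2^{-d^C}|G|\ge1$ values of $w$. One of these differs from $\pi(u)$, and it gives a corner.

A nondeterministic protocol with $b$ bits covers $\{(u,w):\pi(u)=w\}$ by $2^b$ of its subsets. Each subset is defined by four conditions, one on the view of each party. One subset contains at least a $2^{-b}$ fraction of the pairs $(u,\pi(u))$. Let $A$ be its projection to $(G^t)^3$. If $b\le d$ then $A$ contains a corner, say with first point $u$ and with common product $w\ne\pi(u)$ at the other three points. Then $(u,w)$ satisfies all four conditions, a contradiction.

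\end{document}
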